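\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{observation}{Observation}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Forb}{\mathrm{Forb}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\BPP}{\mathrm{BPP}}
\newcommand{\Ppoly}{\mathrm{P/poly}}

\title{The approximability of independent sets and colorings in every monotone class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
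\maketitle

\begin{abstract}
We determine the exponent of the best approximation ratio for the independence number and the chromatic number on every class of graphs that is closed under taking subgraphs. If $\gamma$ is the largest number such that all $n$-vertex graphs in the class have an independent set of size $n^{\gamma-o(1)}$, then the exponent is $1-\gamma$, assuming that satisfiability requires superpolynomial circuits at all large input lengths. For the problem of finding a good independent set or coloring, the same formula holds with $\gamma$ replaced by its constructive analogue. The reduction hides a hard instance inside an arbitrary Ramsey graph by means of random vertex labelings, and needs no structural information about that graph. It also applies to uniform hypergraphs and to problems of Erd\H{o}s--Rogers type.
\end{abstract}

\section{Introduction}

A class $\cC$ of graphs is \emph{monotone} if it is closed under isomorphism and under deleting vertices and edges. The basic example is the class $\Forb(H)$ of graphs that do not contain $H$ as a (not necessarily induced) subgraph. All our classes contain graphs of arbitrarily large order, and $n$ denotes the order of the input. We study how well the independence number $\alpha$ and the chromatic number $\chi$ can be approximated on such a class.

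For the class of all graphs the answer is classical. By results of H{\aa}stad~\cite{Has} and Feige and Kilian~\cite{FK}, derandomized by Zuckerman~\cite{Zuc}, it is NP-hard to approximate either parameter within a factor $n^{1-\eps}$. On smaller classes, Ramsey theory offers something better. Define the \emph{Ramsey exponent} of $\cC$ by
\[
\gamma(\cC):=\sup\{\beta\ge 0 \mid \alpha(\Gamma)=\Omega(n^{\beta})\text{ for all $n$-vertex }\Gamma\in\cC\}.
\]
For instance, $1/\gamma(\Forb(H))$ is the infimum of all $b$ for which the Ramsey number $r(H,K_t)$ is $O(t^b)$. Removing large independent sets one after another, we see that every $\Gamma\in\cC$ satisfies
\begin{equation}\label{eq:trivial}
n^{\gamma(\cC)-o(1)}\le\alpha(\Gamma)\le n
\qquad\text{and}\qquad
1\le \chi(\Gamma)\le n^{1-\gamma(\cC)+o(1)}.
\end{equation}
Hence both parameters can be estimated within a factor $n^{1-\gamma(\cC)+o(1)}$ by an algorithm that never looks at the edges. Often the underlying Ramsey argument is also constructive. The argument of Erd\H{o}s and Szekeres~\cite{ES} finds an independent set of size $\Omega(n^{1/(s-1)})$ in any $K_s$-free graph, and Wigderson's coloring algorithm~\cite{Wig} is built on the same recursion.

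One might expect a more careful algorithm to beat \eqref{eq:trivial}, at least on some classes. It does so dramatically on some classes that are only closed under \emph{induced} subgraphs: perfect graphs have Ramsey exponent $0$, yet both parameters can be computed exactly~\cite{GLS}.

Bonnet, Thomass\'e, Tran and Watrigant~\cite{BTTW} began a systematic study of independent set approximation in graphs with a forbidden induced subgraph, and asked for the best exponent of $n$ in the ratio. For triangle-free graphs they showed that, unless $\NP\subseteq\BPP$, this exponent $\rho$ satisfies
\begin{equation}\label{eq:bttw}
1/4\le\rho\le 1/2,
\end{equation}
and they also obtained polynomial hardness for graphs of any fixed girth. Recently Bonnet~\cite{Bon} closed the gap in \eqref{eq:bttw} by proving that
\begin{equation}\label{eq:bonnet}
\rho=1/2.
\end{equation}
He extended the lower bound, with an explicit exponent, to every finite family of forbidden subgraphs that all contain cycles. He also pointed out that \eqref{eq:bonnet} was the only known tight polynomial factor for a class with finitely many forbidden induced subgraphs.

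A general answer faces an obvious difficulty. A reduction that matches \eqref{eq:trivial} has to produce nearly optimal Ramsey graphs, and for most classes we have no idea what these look like. The value $\gamma(\Forb(K_s))=1/(s-1)$ was established for all $s$ only this year, by Brada\v{c}~\cite{Bra}. For the four-cycle, the classical bounds place the Ramsey exponent between $1/2$ and $2/3$, and its value is unknown.

\subsection{Our results}

We answer the question for all monotone classes at once. Since the classes are arbitrary, we work with non-uniform algorithms. An \emph{efficient algorithm} on $\cC$ is a family of Boolean circuits of size polynomial in $n$, required to be correct only on members of $\cC$. Our lower bounds use the almost-everywhere form of the conjecture $\NP\not\subseteq\Ppoly$.
\begin{quote}
\textbf{Hypothesis (H).} For every polynomial $p$ and all sufficiently large $\ell$, no circuit of size $p(\ell)$ decides the satisfiability of all Boolean formulas of length at most $\ell$.
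\end{quote}

\subsubsection{Estimating the optimum}

An algorithm \emph{estimates} a parameter within a factor $R$ if it outputs a number $z$ such that the parameter lies in $[z,Rz]$. The \emph{estimation exponent} of the parameter on $\cC$ is the infimum of all $\rho\ge0$ for which an efficient algorithm achieves $R=O(n^\rho)$. Our first theorem says that \eqref{eq:trivial} can never be improved by a power of $n$.

\begin{theorem}\label{thm:estimate}
Assume \textup{(H)}. On every monotone class $\cC$, the estimation exponents of the independence number and of the chromatic number both equal $1-\gamma(\cC)$.
\end{theorem}

The theorem does not require us to know $\gamma(\cC)$, and it can be read in either direction. For example, a well-known conjecture of Erd\H{o}s (see \cite{CG}) is equivalent to an algorithmic statement.

\begin{corollary}\label{cor:C4}
Assume \textup{(H)}. Then $r(C_4,K_t)=O(t^{2-c})$ for some $c>0$ if and only if the independence number can be efficiently estimated on $\Forb(C_4)$ within a factor $O(n^{1/2-c'})$ for some $c'>0$.
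\end{corollary}

\subsubsection{Finding a solution}

The \emph{search exponent} is defined like the estimation exponent, except that the algorithm must output an independent set, or a proper coloring, within a factor $O(n^\rho)$ of the optimum. Let $\gamma^*(\cC)$ be the supremum of all $\beta\ge 0$ for which an efficient algorithm \emph{finds} an independent set of size $\Omega(n^\beta)$ in every $n$-vertex member of $\cC$.

\begin{theorem}\label{thm:search}
Assume \textup{(H)}. On every monotone class $\cC$, the search exponents for independent sets and for colorings both equal $1-\gamma^*(\cC)$.
\end{theorem}

Thus any approximation algorithm can be converted into a constructive Ramsey bound of the same strength. Knowing that the input has a huge independent set is of no help in finding a large one. The exponents $\gamma$ and $\gamma^*$ can differ, as we show in Proposition~\ref{prop:separation}.

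\subsubsection{Hypergraphs and Erd\H{o}s--Rogers problems}

Let $k\ge2$, and let $\cF$ be a finite non-empty family of $k$-uniform hypergraphs (\emph{$k$-graphs}), each with at least one edge. A set of vertices in a $k$-graph $\Gamma$ is \emph{$\cF$-free} if none of its subsets induces a member of $\cF$. Write $\alpha_\cF(\Gamma)$ for the largest size of an $\cF$-free set, and $\chi_\cF(\Gamma)$ for the least number of $\cF$-free sets that partition $V(\Gamma)$. If $\cF$ consists of a single edge, these are $\alpha$ and $\chi$. If $\cF=\{K_s\}$, then $\alpha_\cF$ is the parameter studied by Erd\H{o}s and Rogers~\cite{ER}.

\begin{theorem}\label{thm:general}
Theorems~\ref{thm:estimate} and~\ref{thm:search} hold for every monotone class of $k$-graphs and every such family $\cF$, with independent sets replaced by $\cF$-free sets throughout, including in the definitions of $\gamma$ and $\gamma^*$.
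\end{theorem}

Whenever the Ramsey exponent is known and has a constructive proof, we obtain an explicit answer. Here are three examples, for which the usual assumption $\NP\not\subseteq\Ppoly$ is enough.

\begin{corollary}\label{cor:explicit}
Suppose that $\NP\not\subseteq\Ppoly$. In each of the following cases, the estimation and search exponents of both the maximization problem and the coloring problem have the stated value, and this value is attained by a deterministic polynomial-time algorithm.
\begin{enumerate}
\item[(a)] $1/(k-1)$, for independent sets in linear $k$-graphs, where $k\ge3$.
\item[(b)] $1/2$, for $K_s$-free sets in $K_{s+1}$-free graphs, where $s\ge2$.
\item[(c)] $1-1/w$, for independent sets in $\Forb(H)$, where $H$ has treewidth $w\ge2$ and contains $K_{w+1}$. This covers every chordal graph $H$ with a triangle.
\end{enumerate}
\end{corollary}

\section{On the reduction}\label{sec:reduction}

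Instead of constructing Ramsey graphs, we take one as given, call it the \emph{host}, and only delete edges from it. Monotonicity then keeps us inside the class. In what follows, all edges of a hypergraph have at least two vertices, and a set is \emph{independent} if it contains no edge.

\begin{definition}[Filtering]
Let $\cH$ be a hypergraph and let $\Lambda$ be a graph, both on $[n]$. We write $\cH\cap\Lambda$ for the hypergraph on $[n]$ formed by those edges of $\cH$ that are cliques of $\Lambda$.
\end{definition}

For a $k$-graph $\Gamma$ on $[n]$, let $\cH_\Gamma$ be the hypergraph whose edges are the sets that induce a member of $\cF$ in $\Gamma$. Its independent sets are exactly the $\cF$-free sets of $\Gamma$.

\begin{observation}\label{obs:filter}
For every graph $\Lambda$ on $[n]$ we have $\chi_\cF(\Gamma\cap\Lambda)\le\chi(\Lambda)$, and every $\cF$-free set of $\Gamma\cap\Lambda$ is independent in $\cH_\Gamma\cap\Lambda$.
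\end{observation}

Indeed, an independent set of $\Lambda$ contains no edge of $\Gamma\cap\Lambda$, while a clique of $\Lambda$ induces the same $k$-graph in $\Gamma\cap\Lambda$ as in $\Gamma$.

Our source of hardness is the gap form of the theorem of Feige and Kilian, as derandomized by Zuckerman.

\begin{theorem}[\cite{FK,Zuc}]\label{thm:FKZ}
For every $\delta>0$ there is a polynomial-time algorithm that maps each Boolean formula $\varphi$ to a graph $G_\varphi$ on $m\ge2$ vertices, such that $\chi(G_\varphi)\le m^\delta$ if $\varphi$ is satisfiable, and $\alpha(G_\varphi)\le m^\delta$ otherwise.
\end{theorem}

All our lower bounds follow from the next proposition, which transfers this gap into any host.

\begin{proposition}\label{prop:main}
Let $r\ge2$ and $0<\eps\le1$, put $\delta=\eps/(13r)$, and let $n$ be sufficiently large. Given a graph $G$ on $m$ vertices with $2\le m\le n^\delta$, one can sample in polynomial time a graph $\Lambda$ on $[n]$ with the following properties.
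\begin{enumerate}
\item[(i)] If $\chi(G)\le m^\delta$, then $\chi(\Lambda)\le n^\eps$.
\item[(ii)] Let $\cH$ be any fixed hypergraph on $[n]$ whose edges have size at most $r$. With probability at least $1-1/n$, every independent set $I$ of $\cH\cap\Lambda$ can be converted into either an independent set of $\cH$ of size at least $n^{-\eps}|I|$, or an independent set of $G$ of size greater than $\sqrt m$.
\end{enumerate}
The conversion is a deterministic polynomial-time procedure, given $G$, $\cH$, $I$ and the random choices that produced $\Lambda$.
\end{proposition}

The graph $\Lambda$ is the randomized graph product of Berman and Schnitger~\cite{BS}. We label $[n]$ with random vertices of $G$ several times, and join two points if they receive adjacent labels at least once. It is well known that $\alpha(\Lambda)$ is then small whenever $\alpha(G)$ is small. The new point is that $\Lambda$ can be intersected with an \emph{arbitrary} host at almost no cost.

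This is not evident from edge counts. A large set spans many edges of the host and many edges of $\Lambda$, but we need a common one. The edges of $\Lambda$ are far from independent, as it is generated from only $O(\log n)$ random bits per vertex. Moreover, the host may contain huge pairs of sets with no edge between them, so no mixing property is available. This also distinguishes our task from the reductions in \cite{BTTW,Bon}, which construct their own random sparse graphs.

The way out is to examine host edges whose ends receive the \emph{same} label. If the host has no large independent set, then almost every vertex of a large set $I$ has an earlier neighbor in $I$ with the same label. If $I$ is independent after filtering, this confines the label of the vertex to an independent set of $G$ that is determined by the earlier labels. Random labels cannot be predicted this well on any set. Counting by sequential exposure into small candidate sets is familiar from the work of Alon and R\"odl~\cite{AR}, although no pseudorandomness is needed here.

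Section~\ref{sec:prediction} carries out the prediction argument, and Section~\ref{sec:iteration} iterates it to prove Proposition~\ref{prop:main}. The main theorems are deduced in Section~\ref{sec:main} and the explicit exponents in Section~\ref{sec:explicit}. We end with some open problems in Section~\ref{sec:remarks}.

\section{Labeling I: Prediction}\label{sec:prediction}

Let $n\ge2$, let $G$ be a graph on $m\ge2$ vertices, and let $L$ be an integer with $m^L\ge n^{12}$. A \emph{round of labelings} is a sequence $\pi_1,\dots,\pi_L$ of independent uniformly random maps $[n]\to V(G)$. We always list the vertices of an edge in increasing order.

\begin{definition}
Let $\cH$ be a hypergraph on $[n]$ and let $j\ge2$. An edge $v_1<\dots<v_s$ \emph{passes test $j$} if $s<j$, or if for some $i\in[L]$ the label $\pi_i(v_j)$ is adjacent in $G$ to each of $\pi_i(v_1),\dots,\pi_i(v_{j-1})$. We write $T_j(\cH)$ for the hypergraph of edges that pass.
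\end{definition}

For a graph and $j=2$, this keeps precisely the edges whose ends receive adjacent labels at least once.

\begin{lemma}\label{lem:prediction}
Fix $\cH$ and $j\ge 2$. With probability at least $1-4/n^2$, every independent set $I$ of $T_j(\cH)$ can be converted, in time polynomial in the sizes of $\cH$, $G$ and the labelings, into either
\begin{enumerate}
\item[(1)] an independent set of $\cH$ of size at least $|I|/(2Lm)$, or
\item[(2)] an independent set of $G$ of size greater than $\sqrt m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I\subseteq[n]$ be any non-empty set. For $v\in I$ and $i\in[L]$, let $B_i(v)$ be the set of all $x\in V(G)$ for which $\cH$ has an edge $v_1<\dots<v_s$ inside $I$ with $s\ge j$,
\[
v_j=v\qquad\text{and}\qquad \pi_i(v_1)=\dots=\pi_i(v_{j-1})=x.
\]
Let $J_i(v)$ be the set of isolated vertices of $G[B_i(v)]$. This is an independent set of $G$. Once $I$ is fixed, it depends only on the labels of vertices smaller than $v$. For $x\in V(G)$, put
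\[
W_{i,x}:=\{v\in I \mid \pi_i(v)=x\text{ and }x\notin B_i(v)\},
\]
and let $S$ be the set of vertices of $I$ that lie in none of the $Lm$ sets $W_{i,x}$.

Suppose now that $I$ is independent in $T_j(\cH)$. We first check that each $W_{i,x}$ is independent in $\cH$. An edge inside $W_{i,x}$ does not pass test $j$, so it has at least $j$ vertices. All of them have label $x$ under $\pi_i$. Its $j$-th vertex $v$ therefore has $x\in B_i(v)$, contrary to $v\in W_{i,x}$.

Next let $v\in S$ and $i\in[L]$. By the definition of $S$ we have $\pi_i(v)\in B_i(v)$. If $\pi_i(v)$ were adjacent to some $x\in B_i(v)$, then the edge witnessing $x\in B_i(v)$ would pass test $j$, and it lies inside $I$. As this is impossible, we conclude that
\begin{equation}\label{eq:predicted}
\pi_i(v)\in J_i(v)\qquad\text{for all }v\in S\text{ and }i\in[L].
\end{equation}

The procedure computes all the sets $W_{i,x}$ and $J_i(v)$, and outputs one that satisfies (1) or (2), respectively. If there is none, then $|S|\ge|I|/2$, and by \eqref{eq:predicted} the following event occurs:
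\[
E(I,S):\qquad \pi_i(v)\in J_i(v)\ \text{ and }\ |J_i(v)|\le\sqrt m\qquad\text{for all }v\in S\text{ and }i\in[L].
\]

It remains to show that this event is unlikely to occur for any pair of sets. Fix arbitrary sets $S\subseteq I\subseteq[n]$ with $|S|\ge|I|/2>0$, and reveal the labels of $1,2,\dots,n$ in this order. When we reach $v\in S$, the sets $J_1(v),\dots,J_L(v)$ are already known, whereas $\pi_1(v),\dots,\pi_L(v)$ are independent and uniform. The conditions at $v$ thus hold with conditional probability at most $m^{-L/2}\le n^{-6}$. Hence
\[
\Pr(E(I,S))\le n^{-6|S|}\le n^{-3|I|}.
\]
There are at most $(2n)^t$ pairs $(I,S)$ with $|I|=t$. So the probability that some $E(I,S)$ occurs is at most $\sum_{t\ge1}(2/n^2)^t\le4/n^2$.
\end{proof}

\section{Labeling II: Iteration}\label{sec:iteration}

One test joins the $j$-th vertex of an edge to all earlier ones. To make the entire edge a clique, we run the tests in succession with fresh labels.

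\begin{proof}[Proof of Proposition~\ref{prop:main}]
Put $L=\lceil 12\log n/\log m\rceil$. Since $2\le m\le n$, we have
\[
n^{12}\le m^L\le n^{13}\qquad\text{and}\qquad L\le13\log_2n.
\]
Take $r-1$ independent rounds of labelings, indexed by $j=2,\dots,r$. Join $u$ and $v$ in $\Lambda$ if $\pi(u)\pi(v)\in E(G)$ for at least one of these $(r-1)L$ labelings $\pi$.

For (i), fix an optimal coloring of $G$, and color $v\in[n]$ by the sequence of colors of its labels. This is a proper coloring of $\Lambda$. If $\chi(G)\le m^\delta$, it uses at most $m^{\delta(r-1)L}\le n^{13\delta r}=n^\eps$ colors.

For (ii), let $\cH_1=\cH$, and let $\cH_j=T_j(\cH_{j-1})$ for $2\le j\le r$, where test $j$ uses round $j$. The hypergraph $\cH_{j-1}$ is determined by the earlier rounds. Conditioning on those rounds, we may apply Lemma~\ref{lem:prediction} to it. With probability at least $1-4r/n^2\ge1-1/n$, the conclusion of the lemma holds for every $j$. Suppose that it does.

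An edge of $\cH_r$ has passed all the tests, so each of its vertices is adjacent in $\Lambda$ to all earlier ones. Hence $\cH_r\subseteq\cH\cap\Lambda$, and any independent set $I$ of $\cH\cap\Lambda$ is independent in $\cH_r$. Apply the procedure of Lemma~\ref{lem:prediction} for $j=r,r-1,\dots,2$, each time to the set just obtained. Either some step returns an independent set of $G$ of size greater than $\sqrt m$, or we end with an independent set of $\cH$ of size at least
\[
\frac{|I|}{(2Lm)^{r-1}}\ge\frac{|I|}{(26\,n^\delta\log_2n)^{r}}\ge n^{-\eps}|I|.
\]
The last inequality holds for large $n$ because $\delta r=\eps/13$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:main}

We prove Theorems~\ref{thm:estimate} and~\ref{thm:search} directly in the generality of Theorem~\ref{thm:general}. Fix $k$, $\cC$ and $\cF$, let $r$ be the largest order of a member of $\cF$, and write $\gamma$ and $\gamma^*$ for the two exponents. A single vertex is always $\cF$-free, so $0\le\gamma^*\le\gamma\le1$.

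We begin with the upper bounds. Suppose that $0\le\beta<1$ and that every $n$-vertex member of $\cC$ has an $\cF$-free set of size at least $an^\beta$, where $a>0$. Then $an^\beta\le\alpha_\cF\le n$, and repeatedly removing such sets gives
\begin{equation}\label{eq:greedy}
1\le\chi_\cF\le\sum_{t=1}^n\frac1{at^\beta}=O(n^{1-\beta}).
\end{equation}
So both estimation exponents are at most $1-\gamma$. If the sets can be found efficiently, then so can the partition. Hence both search exponents are at most $1-\gamma^*$.

The lower bounds share the following setup. Given $0<\eps\le1$, let $\delta$ be as in Proposition~\ref{prop:main}, and let $\varphi\mapsto G_\varphi$ be the map of Theorem~\ref{thm:FKZ} for this $\delta$. Note that $\delta<1/2$. Choose $c\in(0,1)$ so small that, for all large $n$, every formula of length at most $\ell:=\lfloor n^c\rfloor$ is mapped to a graph with at most $n^\delta$ vertices. Formulas are encoded as binary strings, so there are fewer than $2^{\ell+1}$ of them. A circuit of size polynomial in $n$ has size polynomial in $\ell$. We allow circuits to use random bits, with which uniform labels can be simulated up to an exponentially small error. By Adleman's argument~\cite{Adl}, a bounded-error circuit can be made deterministic at polynomial cost.

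\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Suppose that $\alpha_\cF$ or $\chi_\cF$ can be efficiently estimated within a factor $O(n^\rho)$ for some $0\le \rho<1-\gamma$. Choose $\eps>0$ with $\rho<1-\gamma-3\eps$. By the definition of $\gamma$, for infinitely many $n$ there is a host $\Gamma\in\cC$ on $[n]$ with $\alpha_\cF(\Gamma)\le n^{\gamma+\eps}$. Fix such a host with $n$ large.

Given a formula $\varphi$ of length at most $\ell$, sample $\Lambda$ from $G_\varphi$ as in Proposition~\ref{prop:main}, and put $\Gamma'=\Gamma\cap\Lambda$. As $\cC$ is monotone, $\Gamma'\in\cC$. If $\varphi$ is satisfiable, then part (i) and Observation~\ref{obs:filter} give
\begin{equation}\label{eq:yes}
\chi_\cF(\Gamma')\le n^\eps\qquad\text{and so}\qquad\alpha_\cF(\Gamma')\ge n^{1-\eps}.
\end{equation}
If $\varphi$ is unsatisfiable, then $\alpha(G_\varphi)\le\sqrt m$, so the second outcome in part (ii) cannot occur. Apply (ii) to $\cH_\Gamma$. Together with Observation~\ref{obs:filter}, it shows that with probability at least $1-1/n$ we have $\alpha_\cF(\Gamma')\le n^\eps\alpha_\cF(\Gamma)$. Therefore
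\begin{equation}\label{eq:no}
\alpha_\cF(\Gamma')\le n^{\gamma+2\eps}\qquad\text{and so}\qquad\chi_\cF(\Gamma')\ge n^{1-\gamma-2\eps}.
\end{equation}

For either parameter, the bounds in \eqref{eq:yes} and \eqref{eq:no} differ by a factor $n^{1-\gamma-3\eps}$, so the estimate tells the two cases apart. Building $\Gamma$ into the circuit and removing the randomness, we obtain polynomial-size circuits that decide all formulas of length at most $\ell$, for infinitely many $\ell$. This contradicts (H).
\end{proof}

\begin{remark}\label{rem:alln}
If for every $\eps>0$ hosts with $\alpha_\cF(\Gamma)\le n^{\gamma+\eps}$ exist for \emph{all} large $n$, then the proof gives circuits for all large $\ell$. In that case $\NP\not\subseteq\Ppoly$ can replace (H) in Theorem~\ref{thm:estimate}.
\end{remark}

For Theorem~\ref{thm:search} we reverse the roles. The host is now the input, and the graphs $G$ are built into the circuit. We need a short list of graphs $G$ such that, for every host, the second outcome of Proposition~\ref{prop:main}(ii) fails for one of them. We obtain it by a sampling argument of the kind used by Lipton and Young~\cite{LY}.

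\begin{proof}[Proof of Theorem~\ref{thm:search}]
Suppose that an efficient algorithm finds, for all large $n$, an $\cF$-free set or a partition into $\cF$-free sets within a factor $n^\rho$ of the optimum. It suffices to prove that $\gamma^*\ge1-\rho-2\eps$ for every $0<\eps\le1$. Let $n$ be large, and let $\cY$ be the set of graphs $G_\varphi$ with $\varphi$ satisfiable and of length at most $\ell$. We use two claims, which are proved below.

\begin{claim}\label{cl:circuit}
There is a deterministic circuit $P$ of size polynomial in $n$ which, given $\Gamma\in\cC$ on $[n]$ and $G\in\cY$, outputs either an $\cF$-free set of $\Gamma$ of size at least $n^{1-\rho-2\eps}$, or an independent set of $G$ of size greater than $\sqrt{|V(G)|}$.
\end{claim}

Say that $\Gamma$ \emph{solves} $G$ if the output is of the second kind.

\begin{claim}\label{cl:half}
For every non-empty set $\cS$ of members of $\cC$ on $[n]$, some $G\in\cY$ is solved by at most half of the members of $\cS$.
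\end{claim}

Let $\cS_0$ consist of all members of $\cC$ on $[n]$, so that $|\cS_0|\le2^{n^k}$. As long as $\cS_{i-1}$ is non-empty, apply Claim~\ref{cl:half} to it to get $G_i\in\cY$, and let $\cS_i$ be the set of those members of $\cS_{i-1}$ that solve $G_i$. After $q\le n^k+1$ steps the set is empty. So every $\Gamma\in\cS_0$ fails to solve at least one of $G_1,\dots,G_q$. Running $P$ on $(\Gamma,G_1),\dots,(\Gamma,G_q)$ therefore finds an $\cF$-free set of $\Gamma$ of size at least $n^{1-\rho-2\eps}$. This is an efficient algorithm, so the theorem follows from the claims.

\begin{proof}[Proof of Claim~\ref{cl:circuit}]
Sample $\Lambda$ from $G$. By Proposition~\ref{prop:main}(i) and Observation~\ref{obs:filter}, the $k$-graph $\Gamma\cap\Lambda\in\cC$ has $\chi_\cF\le n^\eps$, and hence $\alpha_\cF\ge n^{1-\eps}$. The assumed algorithm thus gives an $\cF$-free set $I$ of $\Gamma\cap\Lambda$ of size at least $n^{1-\rho-\eps}$. If it outputs a partition, we take the largest part.

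By Observation~\ref{obs:filter}, the set $I$ is independent in $\cH_\Gamma\cap\Lambda$. Proposition~\ref{prop:main}(ii) converts it into an output of the required form with probability at least $1/2$. The dependence of $I$ on $\Lambda$ is harmless, because (ii) holds for all independent sets simultaneously.

Whether an output has the required form can be checked in polynomial time. After $n^k+\ell+2$ independent trials, the probability that all of them fail is at most $2^{-n^k-\ell-2}$. There are at most $2^{n^k+\ell+1}$ pairs $(\Gamma,G)$, so one choice of the random bits works for all pairs. We fix this choice.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:half}]
Suppose that every $G\in\cY$ is solved by more than half of $\cS$. Pick $\Gamma_1,\dots,\Gamma_{\ell+1}$ from $\cS$ independently and uniformly at random. A given $G\in\cY$ is solved by none of them with probability less than $2^{-\ell-1}$. As $|\cY|<2^{\ell+1}$, we can fix the choice so that every $G\in\cY$ is solved by some $\Gamma_i$.

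Given a formula $\varphi$ of length at most $\ell$, run $P$ on each pair $(\Gamma_i,G_\varphi)$. Accept if one of the outputs is an independent set of $G_\varphi$ of size greater than $\sqrt{|V(G_\varphi)|}$. Every satisfiable formula is accepted. For an unsatisfiable formula no such set exists, so it is rejected. The size of this circuit is bounded by a polynomial in $\ell$ that does not depend on $\cS$. For large $n$ this contradicts (H).
\end{proof}

Both claims are established, and with them Theorems~\ref{thm:search} and~\ref{thm:general}.
\end{proof}

\section{Explicit Exponents}\label{sec:explicit}

Corollary~\ref{cor:C4} is immediate from Theorem~\ref{thm:estimate}, since both of its statements say that $\gamma(\Forb(C_4))>1/2$.

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
In each case we give a number $\beta<1$, hosts with $\alpha_\cF\le n^{\beta+o(1)}$ for all large $n$, and a deterministic polynomial-time algorithm that finds an $\cF$-free set of size $\Omega(n^\beta)$. By \eqref{eq:greedy}, the ratio $O(n^{1-\beta})$ is then attained for all four problems. By Remark~\ref{rem:alln}, the estimation exponents are at least $1-\beta$. So are the search exponents, since a solution yields an estimate.

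(a) Here $\beta=(k-2)/(k-1)$. R\"odl and \v{S}i\v{n}ajov\'a~\cite{RS} showed that there are linear $k$-graphs on $n$ vertices with independence number $O(n^\beta(\log n)^{1/(k-1)})$. Conversely, a linear $k$-graph has at most $n^2$ edges. Keep each vertex with probability $p=\frac12n^{-1/(k-1)}$, and delete one vertex from each surviving edge. In expectation at least $pn-p^kn^2\ge pn/2$ vertices remain. The method of conditional expectations makes this deterministic.

(b) Here $\beta=1/2$. Morris, Sahasrabudhe and Verstra\"ete~\cite{MSV} proved that there are $K_{s+1}$-free graphs on $n$ vertices whose $K_s$-free sets have size $O(\sqrt{n\log n})$. Conversely, in a $K_{s+1}$-free graph all neighborhoods are $K_s$-free. If none has size at least $\sqrt n$, then any maximal independent set has size $\Omega(\sqrt n)$.

(c) Here $\beta=1/w$. Brada\v{c}~\cite{Bra} proved that $r(K_{w+1},K_t)=\Omega(t^w/(\log t)^{2w-2})$, and every $K_{w+1}$-free graph belongs to $\Forb(H)$. This provides the hosts. The matching bound $r(H,K_t)=O(t^w)$ is due to Brada\v{c}, Gishboliner and Sudakov~\cite{BGS}. We include a clique-counting proof to show that it is algorithmic.

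Let $h=|V(H)|$, let $\Gamma\in\Forb(H)$, and let $N_j$ be the number of ordered $j$-cliques of $\Gamma$, with $N_0=1$. We claim that
\begin{equation}\label{eq:cliques}
N_{w+1}\le(w+1)hN_w.
\end{equation}
Otherwise $\Gamma$ has more than $h$ times as many $(w+1)$-cliques as $w$-cliques. Start with the family of all $(w+1)$-cliques. While some $w$-clique lies in between $1$ and $h-1$ members of the family, discard those members. A non-empty family remains, in which every $w$-subset of a member lies in at least $h$ members. Any $w$-tree on $h$ vertices can now be embedded greedily, sending each of its $(w+1)$-cliques to a member of the family. As $H$ is contained in such a $w$-tree, this proves \eqref{eq:cliques}.

For each $0\le j\le w-1$ and each $j$-clique, run the minimum-degree greedy algorithm on its common neighborhood. Let $\tau\ge1$ be the largest size of an independent set found. If a common neighborhood has $v$ vertices and $e$ edges, then Tur\'an's bound, which this algorithm achieves, gives $v^2\le\tau(v+2e)$. Summing over ordered $j$-cliques and using the Cauchy--Schwarz inequality, we get
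\[
N_{j+1}^2\le\tau N_j(N_{j+1}+N_{j+2}).
\]
Put $x_j=N_{j+1}/N_j$, or $x_j=0$ if $N_j=0$. Then $x_j\le\tau(1+x_{j+1})$ for $0\le j\le w-1$, and so $n=x_0\le\tau^w(w+x_w)$. By \eqref{eq:cliques} we have $x_w\le(w+1)h$, whence $\tau=\Omega(n^{1/w})$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

$\bullet$ \textbf{Estimation versus search.}
In the examples above $\gamma=\gamma^*$. In general the two exponents can be almost as far apart as possible, so Theorems~\ref{thm:estimate} and~\ref{thm:search} are different statements.

\begin{proposition}\label{prop:separation}
Suppose that $\NP\not\subseteq\Ppoly$. For every $0<\beta<1/3$ there is a monotone class $\cC$ of graphs with $\gamma(\cC)\ge1-\beta$ and $\gamma^*(\cC)\le2\beta$.
\end{proposition}

\begin{proof}
Let $D=\lceil4/\beta\rceil$, and let $\cC$ consist of the graphs in which, for every $s$, all subgraphs on $s$ vertices have chromatic number at most $2Ds^\beta$. Clearly $\cC$ is monotone and $\gamma(\cC)\ge1-\beta$.

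With high probability the random graph $G(n,n^{-\beta})$ has independence number at most $3n^\beta\ln n$. The probability that some set of $s\le n^{\beta/2}$ vertices spans at least $Ds$ edges is at most
\[
\sum_{1\le s\le n^{\beta/2}}\bigl(n(sn^{-\beta})^D\bigr)^s\le\sum_{s\ge1}n^{-s}=o(1).
\]
So for all large $n$ there is a graph $\Gamma$ on $[n]$ with $\alpha(\Gamma)\le3n^\beta\ln n$, all of whose subgraphs on at most $n^{\beta/2}$ vertices are $2D$-colorable.

Run the reduction of Section~\ref{sec:main} with this host and $\eps=\beta^2/2$. If $\varphi$ is satisfiable, then $\chi(\Gamma\cap\Lambda)\le n^\eps\le s^\beta$ for all $s\ge n^{\beta/2}$, and hence $\Gamma\cap\Lambda\in\cC$. If $\varphi$ is unsatisfiable, then with high probability $\alpha(\Gamma\cap\Lambda)\le 3n^{\beta+\eps}\ln n\le n^{2\beta}$. If $\gamma^*(\cC)>2\beta$, we could therefore decide $\varphi$ by running the corresponding algorithm on $\Gamma\cap\Lambda$ and checking whether it returns an independent set of size greater than $n^{2\beta}$.
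\end{proof}

We do not know whether this can happen when only finitely many subgraphs are forbidden.

\begin{question}
Is $\gamma^*(\Forb(H))=\gamma(\Forb(H))$ for every graph $H$ containing a cycle?
\end{question}

$\bullet$ \textbf{Uniform reductions.}
In Theorem~\ref{thm:estimate}, non-uniformity is needed only to supply the host. If nearly optimal hosts of every large order can be sampled in randomized polynomial time, then the same proof gives hardness for uniform algorithms unless $\NP\subseteq\BPP$. A deterministic reduction with the gap \eqref{eq:yes}--\eqref{eq:no} would be considerably stronger, since on unsatisfiable formulas it would output explicit nearly optimal Ramsey graphs. For $K_s$-free graphs, the recent explicit construction of Verbeken~\cite{Ver} has exponent about $s/(2\log_2s)$, rather than $s-1$.

\medskip
$\bullet$ \textbf{Hereditary classes.}
Our reduction deletes edges, so it leaves the question of \cite{BTTW} open for general forbidden induced subgraphs. It does give lower bounds for a hereditary class through its monotone subclasses. For example, local search achieves the ratio $O(\sqrt n)$ on graphs with no induced four-cycle~\cite{BTTW}. Under (H), Theorem~\ref{thm:estimate} shows that the exponent $1/2$ is optimal if Erd\H{o}s's conjecture in Corollary~\ref{cor:C4} is false. It would be interesting to decide this without settling the conjecture.

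\end{document}
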